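\documentclass{amsproc}
\usepackage{amssymb, amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}
\title[Construction of all Parseval wavelets from filter systems]
{Construction of all Parseval wavelets from generalized filter systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
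We determine which generalized filter systems produce Parseval wavelets in $L^2(\R^d)$, and show that every Parseval multiwavelet for an expansive integer matrix $A$ is produced in this way. The main step is a sharp bound: if there are $L$ generators, the multiplicity function of the space of negative dilates has integral at most $L/(|\det A|-1)$. We then show that the dilates of this space have trivial intersection for every real expansive matrix. This answers Baggett's problem in all dimensions and for any finite number of generators. The answer becomes negative if expansiveness is weakened to $|\det A|>1$.
\end{abstract}
\maketitle

\section{Introduction}

A wavelet in $L^2(\R^d)$, for translation by $\Z^d$ and dilation by an expansive matrix $A$, can be approached through three kinds of data:
\begin{enumerate}
\item generators $\Psi=(\psi_1,\dots,\psi_L)$, whose translates and dilates form an orthonormal basis or a Parseval frame;
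\item a generalized multiresolution analysis (GMRA), which is a nested scale of subspaces $V_n$ with dense union and trivial intersection;
\item a low-pass and a high-pass filter, which are periodic matrix functions relating one scale to the next.
\end{enumerate}
For orthonormal wavelets and integer $A$, generators lead to a GMRA \cite{BMM}, and a GMRA leads to filters \cite{BCM}. For Parseval frames the theory has mostly run in the other direction, starting from the filters.

Lawton \cite{L} showed that every trigonometric conjugate mirror low-pass filter yields a Parseval wavelet, and Bratteli and Jorgensen \cite{BJ} treated Lipschitz filters. Baggett, Jorgensen, Merrill and Packer \cite[Theorem 3.4]{BJMP} proved the following matrix version. Let $A$ be an integer matrix, $B=A^t$ and $N=|\det A|$. Let $H,G$ be generalized filters for a bounded multiplicity function, with $H$ Lipschitz near $0$ and $H(0)=\sqrt N\operatorname{diag}(1,0,\dots,0)$. If $F(x)$ is the first column of
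$$\prod_{q=1}^\infty N^{-1/2}H(B^{-q}x),$$
then
$$\widehat\Psi(Bx)=N^{-1/2}G(x)F(x)$$
defines a Parseval multiwavelet, and the components of $F$ are the Fourier transforms of generators of a GMRA. They asked whether the core of this GMRA is the \emph{space of negative dilates} $V_0(\Psi)$, the closed span of the wavelets at scales $j<0$.

The hypotheses on the filters can be relaxed. The scalar dyadic case is characterized in \cite{PSWX}, and weak low-pass conditions for abstract GMRAs are given in \cite{BFMP}. Bownik and Rzeszotnik \cite{BR09} extended the unitary extension principle of Ron and Shen \cite{RS} to matrix masks of arbitrary size, and showed that their scheme recovers all orthonormal wavelets.

Recovering all \emph{Parseval} wavelets is harder, because the size of the filters is governed by the multiplicity function of $V_0(\Psi)$, which a priori could be infinite everywhere. This is tied to a problem posed by Baggett in 1999 (see \cite{BR20}): must the dilates of $V_0(\Psi)$ have trivial intersection? The answer is yes if the multiplicity is finite on a set of positive measure \cite{BR09,Bo09,BFMP}. On the other hand, there are frame wavelets with bounds $1$ and $1+\varepsilon$ for which $V_0(\Psi)=L^2(\R)$ \cite{BR05}. An affirmative answer for one dyadic generator on the line is the subject of a preprint of Dai \cite{Dai}, on which we do not rely. Other links between Parseval wavelets and refinable structures are given by Han \cite{Han} and, in a larger Hilbert space, by Dutkay, Han, Picioroaga and Sun \cite{DHPS}.

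Our aim is to turn the theorem of \cite{BJMP} into a description of all Parseval multiwavelets, and to settle Baggett's problem for all expansive dilations. Section 2 sets out the definitions and the known facts that we use.

In Section 3 we take $A$ integral and prove that the multiplicity function $m_\Psi$ of $V_0(\Psi)$ always satisfies
$$\int_{\T^d}m_\Psi(\omega)\,d\omega\le\frac{L}{N-1}.$$
The idea is that passing to the next scale is a perturbation of rank at most $L$, so one can count eigenvalues above a threshold and let the threshold tend to zero. The main result, Theorem \ref{main}, follows. Without any boundedness, continuity or prescribed value at $0$, a filter system yields a Parseval multiwavelet exactly when its infinite products do not degenerate to zero. The core of the resulting GMRA is $V_0(\Psi)$, and every Parseval multiwavelet arises in this way. The passage from filters to frames overlaps with \cite{BR09}; the new points are the bound and the converse.

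In Section 4 we let $A$ be any real expansive matrix. Then $V_0(\Psi)$ need not be invariant under any lattice, and there is no multiplicity function. We prove that the intersection is nevertheless trivial, and show by examples that the hypotheses are needed.

\section{Generalized filters and Gram kernels}

Let $A$ be a real $d\times d$ matrix whose eigenvalues all have modulus greater than $1$. Put $B=A^t$, $N=|\det A|$ and $\Gamma_j=B^j\Z^d$, and let $\cG$ be the countable group generated by all the $\Gamma_j$. We write $T_zf=f(\cdot+z)$, $Df=\sqrt N f(A\,\cdot)$ and $\widehat f(x)=\int f(t)e^{-2\pi i\langle x,t\rangle}dt$. All functions are represented by Borel functions.

\begin{definition}
A finite family $\Psi=(\psi_1,\dots,\psi_L)$ in $L^2(\R^d)$ is a \emph{Parseval multiwavelet} if
$$\sum_{j\in\Z}\sum_{k=1}^L\sum_{z\in\Z^d}|\langle f,D^jT_z\psi_k\rangle|^2=\|f\|^2\qquad(f\in L^2(\R^d)).$$
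We let $V_n(\Psi)$ be the closed span of the $D^jT_z\psi_k$ with $j<n$. A \emph{GMRA} is an increasing sequence of closed subspaces $V_n=D^nV_0$ with dense union and trivial intersection, whose \emph{core} $V_0$ is invariant under all $T_z$.
\end{definition}

View $\widehat\Psi(x)$ as a vector in $\C^L$, and define positive semidefinite kernels
$$p_j(x,y)=\langle\widehat\Psi(B^{-j}x),\widehat\Psi(B^{-j}y)\rangle\,\chi_{\Gamma_j}(x-y).$$
Let $I(x,y)$ be $1$ if $x=y$ and $0$ otherwise. Identities and inequalities between kernels are understood as matrix statements on almost every coset of $\cG$. The characterization of Parseval wavelets \cite{CCMW,HLW} then reads as follows.

\begin{theorem}\label{char}
A finite family $\Psi$ in $L^2(\R^d)$ is a Parseval multiwavelet if and only if $\sum_{j\in\Z}p_j=I$, the sum converging entrywise.
\end{theorem}

For a Parseval multiwavelet we put
\begin{equation}\label{q}
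q=\sum_{j<0}p_j=I-\sum_{j\ge0}p_j ,
\end{equation}
so that $0\le q\le I$. We will also need a standard count.

\begin{lemma}\label{count}
Let $\Gamma\subset\R^d$ be a discrete subgroup and $W$ a bounded set. As $n\to\infty$, the quantity $\sup_x\#((x+\Gamma)\cap B^nW)$ is $O(N^n)$. It is $o(N^n)$ if $\Gamma$ has rank less than $d$.
\end{lemma}
\begin{proof}
Enlarge $\Gamma$ to a lattice with a bounded fundamental domain $\Omega$. The sets $B^{-n}(y+\Omega)$, for $y\in(x+\Gamma)\cap B^nW$, are disjoint and have measure $N^{-n}|\Omega|$. They lie within distance $\varepsilon_n=\sup_{t\in\Omega}\|B^{-n}t\|\to0$ of the intersection of $W$ with an affine subspace of dimension $\operatorname{rank}\Gamma$. This neighborhood has measure $O(1)$, and $O(\varepsilon_n)$ if the subspace is proper.
\end{proof}

From here to the end of Section 3, $A$ has integer entries. We identify functions on $\T^d=\R^d/\Z^d$ with periodic functions. Each $\omega\in\T^d$ has $N$ preimages under $B$, which we label measurably as $\omega_0,\dots,\omega_{N-1}$.

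The \emph{fiber} of $f\in L^2(\R^d)$ at $\omega$ is the restriction $f_\omega$ of $\widehat f$ to $\omega+\Z^d$. A closed subspace invariant under all $T_z$ has the form $\{f:f_\omega\in J(\omega)\text{ a.e.}\}$, and its \emph{multiplicity function} is $\dim J(\omega)$; see \cite{Bo00}. For $\phi\in L^2(\R^d)$ and $j\ge0$, Parseval's identity for Fourier series gives
\begin{equation}\label{fiber}
\sum_{z}|\langle f,D^jT_z\phi\rangle|^2=\int_{\T^d}\sum_C\Big|\sum_{x\in C}\widehat f(x)\overline{\widehat\phi(B^{-j}x)}\Big|^2d\omega,
\end{equation}
where $C$ runs over the cosets of $\Gamma_j$ in $\omega+\Z^d$.

\begin{definition}
Let $m:\T^d\to\{0,1,2,\dots\}$ and $\widetilde m:\T^d\to\{0,\dots,L\}$ be measurable. A \emph{generalized filter system} consists of measurable matrices $H(\omega)$ and $G(\omega)$, of sizes $m(B\omega)\times m(\omega)$ and $\widetilde m(B\omega)\times m(\omega)$, such that
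$$U(\omega)=\frac1{\sqrt N}\begin{pmatrix}H(\omega_0)&\cdots&H(\omega_{N-1})\\G(\omega_0)&\cdots&G(\omega_{N-1})\end{pmatrix}$$
is unitary almost everywhere. A \emph{refinable vector} is a measurable function $F$ on $\R^d$ with $F(x)\in\C^{m(x)}$ and
\begin{equation}\label{refine}
F(Bx)=N^{-1/2}H(x)F(x)\quad\text{a.e.}
\end{equation}
Since $N^{-1/2}H$ is a contraction, the nondecreasing limit
$$\kappa_F(x)=\lim_{n\to\infty}\|F(B^{-n}x)\|^2\in[0,\infty]$$
exists and is $B$-invariant. We call $F$ \emph{normalized} if $\kappa_F=1$ almost everywhere.
\end{definition}

Vectors and matrices are padded with zeros when convenient. Unitarity of $U$ expresses the filter equations of \cite{BCM,BJMP} (see \cite[Theorem 2.5]{BJMP}), and it forces the consistency equation
\begin{equation}\label{cons}
\sum_{l=0}^{N-1}m(\omega_l)=m(\omega)+\widetilde m(\omega).
\end{equation}
We do not assume that $m$ is bounded. The next lemma shows that it is automatically integrable.

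\begin{lemma}\label{integrable}
If $r:\T^d\to[0,\infty)$ is measurable and $\sum_lr(\omega_l)\le r(\omega)+L$ almost everywhere, then $\int r\le L/(N-1)$.
\end{lemma}
\begin{proof}
Let $\mathcal Lg(\omega)=N^{-1}\sum_lg(\omega_l)$. The operator $\mathcal L^n$ is a contraction of $L^2(\T^d)$ that annihilates every character with frequency outside $A^n\Z^d$. As $\bigcap_nA^n\Z^d=\{0\}$, we have $\mathcal L^ng\to\int g$ in $L^2$. Iterating the hypothesis gives
$$\mathcal L^n\min(r,t)\le\mathcal L^nr\le N^{-n}r+\frac L{N-1}.$$
Let $n\to\infty$ along a subsequence on which the left side converges almost everywhere, and then let $t\to\infty$.
\end{proof}

\section{From filters to Parseval wavelets and back}

We begin with the exact substitute for the Lipschitz and low-pass conditions. Write
$$\Pi_n(x)=\prod_{q=1}^nN^{-1/2}H(B^{-q}x),$$
with $q$ increasing from left to right. These products need not converge.

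\begin{proposition}\label{exist}
A generalized filter system has a normalized refinable vector if and only if
\begin{equation}\label{lowpass}
\text{for a.e. $x$ there is $k\ge0$ with}\quad\inf_n\|\Pi_n(B^{-k}x)\|>0.
\end{equation}
\end{proposition}
\begin{proof}
If $F$ is normalized, then $\|F\|\le1$, and so $\|F(y)\|\le\|\Pi_n(y)\|$ for all $n$. Since $F(B^{-k}x)\ne0$ for large $k$, this gives \eqref{lowpass}.

Conversely, the finite matrices $\Pi_n(x)\Pi_n(x)^*$ decrease to a positive contraction $R(x)$, and
$$R(x)=\Pi_n(x)R(B^{-n}x)\Pi_n(x)^*.$$
By \eqref{lowpass}, there is a measurable set $\Omega$ that meets almost every $B$-orbit exactly once and on which $R\ne0$. To obtain it, take any measurable cross-section and move each of its points $x$ to the first $B^{-k}x$ at which $R\neq0$.

For $x\in\Omega$ choose $u$ measurably with $\langle R(x)u,u\rangle=1$, and put $u_n=\Pi_n(x)^*u$. Then $\|u_n\|\to1$. Define
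$$F(B^{-n}x)=R(B^{-n}x)u_n\qquad(n\ge0).$$
With $h=N^{-1/2}H(B^{-n-1}x)$ we have $R(B^{-n}x)=hR(B^{-n-1}x)h^*$ and $u_{n+1}=h^*u_n$. Thus \eqref{refine} holds on the backward orbit, and we use it to define $F$ on the forward orbit. Finally, $\langle F(B^{-n}x),u_n\rangle=\langle R(x)u,u\rangle=1$, so
$$\|u_n\|^{-1}\le\|F(B^{-n}x)\|\le\|u_n\|.$$
Hence $F$ is normalized.
\end{proof}

The next theorem makes it possible to go back from wavelets to filters. For orthonormal wavelets, the multiplicity is the trace of a fiber Gramian (see \cite{RS03}). In general it is the rank, which the trace does not bound from above.

\begin{theorem}\label{bound}
Let $\Psi=(\psi_1,\dots,\psi_L)$ be a Parseval multiwavelet for an expansive integer matrix. Then $\{V_n(\Psi)\}$ is a GMRA, and the multiplicity function $m_\Psi$ of its core satisfies
$$\frac1{N-1}\sum_{k=1}^L\|\psi_k\|^2\le\int_{\T^d}m_\Psi(\omega)\,d\omega\le\frac L{N-1}.$$
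In particular, the upper bound is attained by every orthonormal multiwavelet.
\end{theorem}
\begin{proof}
By the second expression in \eqref{q}, $q(x,y)=0$ unless $x-y\in\Z^d$. Let $Q(\omega)$ and $P(\omega)$ be the operators on $\ell^2(\omega+\Z^d)$ with matrices $q$ and $p_0$. Let $\mathsf Q$ be the positive operator on $L^2(\R^d)$ defined by
$$\langle\mathsf Qf,f\rangle=\sum_{j<0}\sum_{k,z}|\langle f,D^jT_z\psi_k\rangle|^2=\|f\|^2-\sum_{j\ge0}\sum_{k,z}|\langle f,D^jT_z\psi_k\rangle|^2.$$
By \eqref{fiber} and \eqref{q}, $\mathsf Q$ acts on fibers by $Q(\omega)$. Its kernel is $V_0(\Psi)^\perp$. Hence $V_0(\Psi)$ is invariant under all $T_z$, the projection $\mathsf E$ onto it acts on fibers by the range projection $E(\omega)$ of $Q(\omega)$, and $m_\Psi(\omega)=\operatorname{rank}Q(\omega)$.

The first expression in \eqref{q} gives
$$\int_{\T^d}\operatorname{tr}Q(\omega)\,d\omega=\sum_{j<0}\int_{\R^d}\|\widehat\Psi(B^{-j}x)\|^2dx=\frac1{N-1}\sum_k\|\psi_k\|^2.$$
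Since $0\le Q(\omega)\le I$, this proves the lower bound. It also shows that $Q(\omega)$ is of trace class almost everywhere.

From $p_j(B^{-1}x,B^{-1}y)=p_{j+1}(x,y)$ we obtain
\begin{equation}\label{step}
q(x,y)+p_0(x,y)=q(B^{-1}x,B^{-1}y).
\end{equation}
The matrix $B^{-1}$ maps $\omega+\Z^d$ bijectively onto the disjoint union of the cosets $\omega_l+\Z^d$. So \eqref{step} is a unitary equivalence
\begin{equation}\label{equiv}
Q(\omega)+P(\omega)\cong\bigoplus_{l=0}^{N-1}Q(\omega_l),\qquad\text{where }\operatorname{rank}P(\omega)\le L.
\end{equation}
For $t>0$, let $r_t(\omega)<\infty$ be the number of eigenvalues of $Q(\omega)$ greater than $t$, counted with multiplicity. By the min--max principle, a perturbation of rank at most $L$ raises this number by at most $L$. Therefore
$$\sum_lr_t(\omega_l)\le r_t(\omega)+L,$$
and Lemma \ref{integrable} gives $\int r_t\le L/(N-1)$. As $t\downarrow0$ we have $r_t\uparrow m_\Psi$, and the upper bound follows.

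It remains to show that the intersection is trivial. This follows from \cite{Bo09}, but the argument of \cite{BJMP} is now short. The diagonal $E(x,x)$ is integrable on $\R^d$, with integral $\int m_\Psi$. Let $\widehat f$ be bounded and supported in a compact set $W$ not containing $0$. By Lemma \ref{count}, the fibers of $D^nf$, $n\ge0$, have squared norms bounded by a constant $C$. They are supported in $B^nW$, so
$$\|\mathsf ED^nf\|^2\le C\int_{B^nW}E(x,x)\,dx\longrightarrow0.$$
Such $f$ are dense, so the projections $D^{-n}\mathsf ED^n$ onto $V_{-n}(\Psi)$ tend strongly to $0$.
\end{proof}

We come to the main theorem.

\begin{theorem}\label{main}
Let $A$ be an expansive integer matrix.
\begin{enumerate}
\item Let $(H,G)$ be a generalized filter system with a refinable vector $F$. The formula
\begin{equation}\label{wavelet}
\widehat\Psi(Bx)=N^{-1/2}G(x)F(x)
\end{equation}
defines a Parseval multiwavelet if and only if $F$ is normalized. Thus $(H,G)$ produces a Parseval multiwavelet if and only if \eqref{lowpass} holds.
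\item If $F$ is normalized, its components are Fourier transforms of functions $\phi_i$ with $\sum_i\|\phi_i\|^2\le L/(N-1)$. The closed span of their translates is $V_0(\Psi)$, which is the core of a GMRA, and $m_\Psi\le m$.
\item Every Parseval multiwavelet with $L$ generators is given by \eqref{wavelet} for some generalized filter system and some normalized refinable vector. One can take
$$\widetilde m\equiv L,\qquad m_\Psi\le m\le m_\Psi+\lceil L/(N-1)\rceil.$$
\end{enumerate}
\end{theorem}
\begin{proof}
Let $\iota_l$ be the inclusion of the $l$th summand in $\bigoplus_l\C^{m(\omega_l)}$. Together, \eqref{refine} and \eqref{wavelet} say that
\begin{equation}\label{block}
\begin{pmatrix}F(x)\\ \widehat\Psi(x)\end{pmatrix}=U(\omega)\,\iota_lF(B^{-1}x)\qquad\text{when }B^{-1}x\in\omega_l+\Z^d.
\end{equation}
Put $q_F(x,y)=\langle F(x),F(y)\rangle\chi_{\Z^d}(x-y)$. Since $U(\omega)$ is unitary, $q_F$ satisfies \eqref{step}. Hence, for integers $a<b$,
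\begin{equation}\label{telescope}
\sum_{a\le j<b}p_j(x,y)=q_F(B^{-b}x,B^{-b}y)-q_F(B^{-a}x,B^{-a}y).
\end{equation}

Suppose first that $\kappa_F\le1$. On a finite subset of $\omega+\Z^d$, the matrix $q_F$ is dominated by $q_F(B^{-b}x,B^{-b}y)$ for every $b>0$. For large $b$ the latter is diagonal, with entries at most $1$. So $q_F\le I$ on this set. Its rank there is at most $m(\omega)$, and taking traces gives
$$\sum_{x\in\omega+\Z^d}\|F(x)\|^2\le m(\omega).$$
By \eqref{cons} and Lemma \ref{integrable}, $\int\|F\|^2\le L/(N-1)$. It follows that $\widehat\Psi$ is square integrable. It also follows that $\sum_{n\ge0}\|F(B^nx)\|^2$ is integrable, so that
\begin{equation}\label{decay}
F(B^nx)\to0\quad\text{a.e. as }n\to\infty.
\end{equation}
Passing to the limit in \eqref{telescope}, we find
$$\sum_{j<0}p_j=q_F,\qquad\sum_{j\in\Z}p_j(x,y)=\kappa_F(x)I(x,y).$$
If $F$ is normalized, Theorem \ref{char} now shows that $\Psi$ is a Parseval multiwavelet, and $q=q_F$. In particular $m_\Psi\le m$. By \eqref{fiber},
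$$\sum_{i,z}|\langle f,T_z\phi_i\rangle|^2=\langle\mathsf Qf,f\rangle,$$
so the translates of the $\phi_i$ span $(\ker\mathsf Q)^\perp=V_0(\Psi)$. With Theorem \ref{bound}, this proves (2).

Now suppose that $F$ is any refinable vector for which $\Psi$ is a Parseval multiwavelet. By \eqref{telescope} and Theorem \ref{char}, $\kappa_F(x)\le\|F(x)\|^2+1<\infty$. The vector $F/\sqrt{1+\kappa_F}$ is refinable, and the preceding paragraph applies to it. Since $\kappa_F$ is $B$-invariant, \eqref{decay} holds for $F$ as well. Then \eqref{telescope} gives $\kappa_F(x)=\sum_jp_j(x,x)=1$. With Proposition \ref{exist}, this proves (1).

To prove (3), let $\Psi$ be a Parseval multiwavelet. By Theorem \ref{bound}, $Q(\omega)$ has finite rank $m_\Psi(\omega)$ almost everywhere. Cholesky factorization, with a fixed enumeration of $\Z^d$, gives a measurable $F(x)\in\C^{m_\Psi(x)}$ with $q_F=q$. (Compare the factorizations for finitely generated spaces in \cite{Han}.) By \eqref{equiv}, the integer
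$$\beta(\omega)=m_\Psi(\omega)+L-\sum_lm_\Psi(\omega_l)$$
lies between $0$ and $L$. We enlarge $m_\Psi$ to absorb this defect. Put $e_0=0$ and
$$e_{n+1}(\omega_l)=\Big\lfloor\frac{e_n(\omega)+\beta(\omega)+l}{N}\Big\rfloor\qquad(0\le l<N).$$
By induction, the $e_n$ are nondecreasing in $n$ and bounded by $\lceil L/(N-1)\rceil$, so they stabilize pointwise to a function $e$. Since $\sum_l\lfloor(a+l)/N\rfloor=a$ for every integer $a$, we have $\sum_le(\omega_l)=e(\omega)+\beta(\omega)$. Thus $m=m_\Psi+e$ satisfies \eqref{cons} with $\widetilde m\equiv L$.

Regard $F(x)$ as a vector in $\C^{m(x)}$. By \eqref{step}, the assignment
$$\iota_lF(B^{-1}x)\longmapsto(F(x),\widehat\Psi(x)),\qquad x\in\omega+\Z^d,$$
with $l$ as in \eqref{block}, preserves inner products. It therefore defines an isometry from a subspace of $\bigoplus_l\C^{m(\omega_l)}$ into $\C^{m(\omega)}\oplus\C^L$. These two spaces have the same dimension, so the Gram--Schmidt process extends the isometry measurably to a unitary $U(\omega)$. The blocks of $\sqrt N\,U(\omega)$ define $H$ and $G$, and \eqref{block} holds. By (1), $F$ is normalized.
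\end{proof}

Under the hypotheses of \cite[Theorem 3.4]{BJMP}, the first column of the infinite product is continuous at $0$ with value $(1,0,\dots,0)^t$, and so it is normalized. Parts (1) and (2) therefore contain that theorem and answer the question that follows it.

\begin{remark}
Suppose that $L=N-1$ and that some nonzero $\psi_k$ has compact support. Then $q(x,x)>0$ almost everywhere, so $m_\Psi\ge1$, and Theorem \ref{bound} forces $m_\Psi\equiv1$. Hence $\{V_n(\Psi)\}$ is a classical multiresolution analysis. A conclusion of this kind was obtained in \cite{BR05} under the assumption that the intersection is trivial.
\end{remark}

\section{The trivial intersection property for real dilations}

Now let $A$ be any real expansive matrix and $\Psi$ a Parseval multiwavelet with $L$ generators. A new difficulty appears already for $A=\sqrt2$ and $\psi$ equal to the Haar wavelet divided by $\sqrt2$. There $V_0(\psi)$ is the closed sum of two spaces of step functions with incommensurable knots, and it is invariant under no nonzero translation.

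In place of fibers we use the finite linear relations among values of Fourier transforms. We show that the relations which hold at all very coarse scales are controlled by finitely many groups, and then remove these groups one at a time.

\begin{definition}
A \emph{relation} is a finitely supported function $c:\R^d\to\C$. We write $c(g)=\sum_xc(x)g(x)$, and $\cC(Y)$ for the space of relations supported in $Y$. A linear space $\cN$ of relations \emph{splits} over a group $\Lambda$ if $c\chi_C\in\cN$ for every $c\in\cN$ and every coset $C$ of $\Lambda$.

We call $\cN$ a \emph{system} if it splits over $\cG$ and, for each finite $S\subset\cG$, the subspace $\cN\cap\cC(x+S)$ of $\C^S$ depends measurably on $x$. We put
$$\rk_\cN(Y)=\dim\cC(Y)/(\cN\cap\cC(Y)),$$
and let $K(\cN)$ be the space of $f\in L^2(\R^d)$ such that, for almost every $x$, we have $c(\widehat f)=0$ for all $c\in\cN\cap\cC(x+\cG)$.
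\end{definition}

The space $K(\cN)$ is closed, since $\cG$ is countable and $L^2$ limits are almost everywhere limits of subsequences. The rank is monotone in $Y$ and is the supremum of its values on finite subsets. If $\cN$ splits over $\Lambda$, the rank is additive over subsets of distinct cosets of $\Lambda$. All the subspaces and dimensions below arise by finite-dimensional linear algebra and countable monotone limits, and so are measurable.

Let $\cN_j$ be the system of all $c$ such that
$$\sum_{x\in C}c(x)\widehat\Psi(B^{-j}x)=0\quad\text{for every coset $C$ of }\Gamma_j,$$
and let $\cN_{<n}=\bigcap_{j<n}\cN_j$. The Fourier transform of $D^jT_z\psi_k$ is $\widehat{\psi_k}(B^{-j}x)$ times a $\Gamma_j$-periodic function. Therefore
\begin{equation}\label{VK}
V_n(\Psi)\subset K(\cN_{<n}).
\end{equation}
Also, $c\in\cN_j$ exactly when $\sum c(x)\overline{c(y)}p_j(x,y)=0$. So for finite $Y$ in almost any coset of $\cG$, $\rk_{\cN_{<0}}(Y)$ is the rank of $q$ on $Y\times Y$.

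By \eqref{q}, $q(x,y)=0$ unless $x-y$ belongs to
$$\Sigma=\Big(\bigcup_{j<0}\Gamma_j\Big)\cap\Big(\bigcup_{j\ge0}\Gamma_j\Big).$$
As $B$ is expansive, $\Sigma$ meets each bounded set in a finite set.

\begin{lemma}\label{fg}
The set $\Sigma$ lies in a finitely generated subgroup $\Lambda$ of $\cG$.
\end{lemma}
\begin{proof}
Let $\pi:\Z[t,t^{-1}]^d\to\cG$ be evaluation at $t=B$. The ring $\Z[t,t^{-1}]$ is Noetherian, so $\ker\pi$ has finitely many generators $v_i$. We may assume that their exponents lie in $[0,n_0]$.

If $\lambda\in\Sigma$, then $\lambda=\pi(u_+)=\pi(u_-)$, where $u_+$ has nonnegative exponents and $u_-$ has negative exponents. Write $u_+-u_-=w_++w_-$, where $w_+$ and $w_-$ are integer combinations of the $t^nv_i$ with $n\ge0$ and $n<0$ respectively. Then $u_+-w_+=u_-+w_-$ has exponents in $[0,n_0]$ and is mapped to $\lambda$. Take $\Lambda=\Gamma_0+\dots+\Gamma_{n_0}$.
\end{proof}

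We fix this $\Lambda$. The next lemma replaces Theorem \ref{bound}. Its proof uses the familiar comparison of von Neumann dimension with ranks on F\o lner sets; compare \cite{El}.

\begin{lemma}\label{rank}
Let $\cN\supset\cN_{<0}$ be a system that splits over a group $\Lambda'\subset\cG$, and suppose that $\Gamma=\Lambda\cap\Lambda'$ is discrete. Then
$$\int_{\R^d/\Gamma}\rk_\cN(x+\Gamma)\,dx\le\frac L{N-1}.$$
\end{lemma}
\begin{proof}
The essentially bounded measurable families of operators on the spaces $\ell^2(x+\cG)$ form the von Neumann algebra $L^\infty(\R^d)\rtimes\cG$. Since translations preserve Lebesgue measure, $\Tr Z=\int_{\R^d}Z(x,x)\,dx$ is a normal trace on it. We use two standard facts \cite[Chapter V]{Ta}: the left and right supports of an element have equal trace, and $\Tr\bigvee_iE_i\le\sum_i\Tr E_i$ for projections $E_i$.

Put
$$U_{j,k}(x,y)=\widehat{\psi_k}(B^{-j}x)\,\chi_{\Gamma_j}(x-y)\,\chi_{B^j[0,1)^d}(y).$$
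Then $\sum_kU_{j,k}U_{j,k}^*=p_j\le I$, and the right support of $U_{j,k}$ has trace at most $N^j$. Fix a ball $W$, and let $Z=\chi_Wq\chi_W$. The range projection $E$ of $Z$ is the supremum of those of the $\chi_WU_{j,k}$ with $j<0$. Hence
$$\Tr E\le L\sum_{j<0}N^j=\frac L{N-1}.$$

The sets $S_0=\Sigma\cap(W-W)$ and $S_1=\Gamma\cap(W-W)$ are finite subsets of $\Lambda$. Let $S\subset\Lambda$ be finite and $Y=(x+S)\cap W$. The space $Z\ell^2(Y)$ lies in the range of $E$, and its elements are supported in $x+S+S_0$. Therefore
$$\rk_\cN(Y)\le\operatorname{rank}q|_{Y\times Y}\le\dim Z\ell^2(Y)\le\sum_{y\in x+S+S_0}E(y,y).$$
Integrating in $x$ gives
\begin{equation}\label{folner}
\int_{\R^d}\rk_\cN((x+S)\cap W)\,dx\le\#(S+S_0)\,\frac L{N-1}.
\end{equation}

For $y\in W$, let
$$w(y)=\frac{\rk_\cN((y+\Gamma)\cap W)}{\#((y+\Gamma)\cap W)},$$
and put $w=0$ off $W$. Distinct cosets of $\Gamma$ in $x+\Lambda$ lie in distinct cosets of $\Lambda'$. Moreover, $(y+\Gamma)\cap W\subset y+S_1$ for $y\in W$. So additivity of the rank gives
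$$\sum_{y\in x+S}w(y)\le\rk_\cN((x+S+S_1)\cap W).$$
By \eqref{folner}, applied to $S+S_1$,
$$\#S\int w\le\#(S+S_1+S_0)\,\frac L{N-1}.$$
Since $\Lambda$ is finitely generated and abelian, we can choose $S$ to make $\#(S+S_1+S_0)/\#S$ arbitrarily close to $1$. Thus
$$\int_{\R^d/\Gamma}\rk_\cN((x+\Gamma)\cap W)\,dx=\int w\le\frac L{N-1}.$$
Now let $W$ increase to $\R^d$.
\end{proof}

We will use the Skolem--Mahler--Lech theorem \cite[Chapter 2]{EPSW} in the following form. Suppose that a linear recurrence sequence has nonzero characteristic roots, and that no quotient of two distinct roots is a root of unity. If it has infinitely many zeros, then it vanishes identically.

\begin{lemma}\label{structure}
There are integers $\rho\ge1$ and $s_0\ge0$, systems $\cN^1,\dots,\cN^{s_0}$, and groups $\Delta_s\subset\Lambda_s\subset\cG$ with the following properties.
\begin{enumerate}
\item $\bigcap_nV_n(\Psi)\subset K(\cN^1\cap\dots\cap\cN^{s_0})$, where an empty intersection means all relations.
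\item $\cN^s$ is invariant under $c\mapsto c\circ B^{\pm\rho}$, splits over $\Lambda_s$, and has finite rank on almost every coset of $\Lambda_s$.
\item $\Lambda_s$ is dense in $\R^d$ and $B^\rho\Lambda_s=\Lambda_s$. The group $\Delta_s$ is finitely generated, and each element of $\Lambda_s$ lies in $B^{-\rho n}\Delta_s$ for all large $n$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Theta$ be the finite set of Galois conjugates of those eigenvalues of $B$ that are algebraic. Choose $\rho$ divisible by the order of every root of unity of the form $\theta/\theta'$ with $\theta,\theta'\in\Theta$. For $1\le s\le\rho$, let $\Lambda_s$ be generated by the vectors that lie in $\Gamma_j$ for infinitely many negative $j\equiv s\pmod\rho$. Clearly $B^\rho\Lambda_s=\Lambda_s$.

We claim that $\Lambda_s\subset B^s\Q^d$. Let $\lambda$ be one of the generators. Infinitely many of the vectors $B^{n\rho-s}\lambda$, $n\ge0$, lie in $\Q^d$, and any $d+1$ of these are dependent over $\Q$. So $p(B)\lambda=0$ for some nonzero $p\in\Q[t]$. After cancelling the irreducible factors that are invertible at $B$, we may assume that all roots of $p$ lie in $\Theta$.

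Let $\ell:\R^d\to\Q$ be any $\Q$-linear map vanishing on $\Q^d$. The sequence $\ell(B^{n\rho-s}\lambda)$ has infinitely many zeros and satisfies a linear recurrence whose roots are among the $\theta^\rho$. By the choice of $\rho$ and the Skolem--Mahler--Lech theorem, it vanishes identically. As $\ell$ was arbitrary, $B^{-s}\lambda\in\Q^d$, proving the claim.

It follows that $\Delta_s=\Lambda\cap\Lambda_s$ is a finitely generated subgroup of $B^s\Q^d$, and so it is discrete. If $\lambda$ is a generator of $\Lambda_s$ and $n$ is large, then $\lambda$ lies in some $\Gamma_j$ with $j\ge-\rho n$ and in another with $j<-\rho n$. Hence $B^{\rho n}\lambda\in\Sigma\cap\Lambda_s\subset\Delta_s$. This proves the last assertion of (3).

Let $\cN^s$ consist of the relations that belong to $\cN_j$ for all sufficiently negative $j\equiv s\pmod\rho$. It is a system, it contains $\cN_{<0}$, and it is invariant under $B^{\pm\rho}$. If $c\in\cN^s$ and $j\equiv s$ is sufficiently negative, then two points of the support of $c$ that are congruent modulo $\Gamma_j$ are congruent modulo $\Lambda_s$. So $\cN^s$ splits over $\Lambda_s$. Since $\bigcap_{s=1}^\rho\cN^s=\bigcup_n\cN_{<n}$, the inclusion in (1) holds for these $\rho$ systems by \eqref{VK}.

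Each finite subset of $\Lambda_s$ lies in $B^{-\rho n}\Delta_s$ for all large $n$. By the invariance of $\cN^s$,
$$\rk_{\cN^s}(x+\Lambda_s)\le\liminf_{n\to\infty}\rk_{\cN^s}(B^{\rho n}x+\Delta_s).$$
For a ball $W$, Fatou's lemma and Lemma \ref{rank} now give
$$\int_W\rk_{\cN^s}(x+\Lambda_s)\,dx\le\frac L{N-1}\liminf_{n\to\infty}N^{-\rho n}\sup_y\#((y+\Delta_s)\cap B^{\rho n}W).$$
By Lemma \ref{count} this is finite, which completes (2).

If $\Delta_s$ has rank less than $d$, the right side is zero. Then $\cN^s$ contains all relations on almost every coset of $\cG$, and we may discard it without affecting (1). For the remaining $s$, the group $\Lambda_s$ contains all the lattices $B^{-\rho n}\Delta_s$ and so is dense. Renumber these as $1,\dots,s_0$.
\end{proof}

The next lemma lets us remove one system at a finite-dimensional cost. Its proof follows the leading-term proof of the Hilbert basis theorem.

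\begin{lemma}\label{codim}
Let $\cN$ and $\cN'$ be systems. Suppose that $\cN$ splits over a dense group $\Lambda_0\subset\cG$ and has finite rank on almost every coset of $\Lambda_0$. Let $\Delta\subset\cG$ be a finitely generated group. Let $X$ be the space of $f\in K(\cN\cap\cN')$ such that, for almost every $x$, we have $c(\widehat f)=0$ for all $c\in\cN'\cap\cC(x+\Delta)$. Then $X$ has finite codimension in $K(\cN\cap\cN')$.
\end{lemma}
\begin{proof}
Let $\mathcal H=\Delta+\Lambda_0$. Since $\mathcal H/\Lambda_0$ is finitely generated, $\mathcal H=\Lambda'\oplus\Z^h$, where $\Lambda'$ contains $\Lambda_0$ with finite index and $\Z^h$ stands for a free subgroup of $\mathcal H$. The system $\cN$ splits over $\Lambda'$ and has finite rank on almost every coset of it. As $\Lambda'$ is dense, every measurable $\Lambda'$-invariant function is almost everywhere constant.

The quotient of $\cC(x+\mathcal H)$ by $\cN\cap\cC(x+\mathcal H)$ is a direct sum $\bigoplus_{\mu\in\Z^h}M_\mu(x)$, where $M_\mu(x)$ is the image of $\cC(x+\mu+\Lambda')$. These summands have a constant finite dimension $b$. Let $J(x)$ be the image of $\cN'\cap\cC(x+\mathcal H)$ in the quotient. For finite $S\subset\Z^h$, put
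$$J_S(x)=J(x)\cap\bigoplus_{\mu\in S}M_\mu(x).$$
This space depends only on $x+\Lambda'$, so its dimension is almost everywhere a constant $n_S$. Also $J_{S+\nu}(x)=J_S(x+\nu)$. We claim that there is a finite $S$ such that
\begin{equation}\label{generate}
J(x)=\sum_{\nu\in\Z^h}J_S(x+\nu)\quad\text{for a.e. }x.
\end{equation}

Order $\Z_{\ge0}^h$ by total degree and then lexicographically. Let $S_\mu$ be the finite set of elements up to and including $\mu$. Let $\ell_\mu(x)\subset M_\mu(x)$ be the space of $\mu$-components of elements of $J_{S_\mu}(x)$. Its dimension is the constant $b_\mu=n_{S_\mu}-n_{S_\mu\setminus\{\mu\}}\le b$. For $\gamma,\nu\in\Z_{\ge0}^h$ we have $S_\gamma+\nu\subset S_{\gamma+\nu}$, and hence
$$\ell_\gamma(x+\nu)\subset\ell_{\gamma+\nu}(x),$$
with equality if $b_\gamma=b_{\gamma+\nu}$.

By Dickson's lemma, every subset of $\Z_{\ge0}^h$ has finitely many coordinatewise minimal elements. Let $S$ be the union of the sets $S_\gamma$, as $\gamma$ runs over the minimal elements of the finitely many level sets of $\mu\mapsto b_\mu$. Every $\mu$ then has the form $\gamma+\nu$ with $\nu\in\Z_{\ge0}^h$, $b_\gamma=b_\mu$ and $S_\gamma\subset S$. So the $\mu$-component of an element of $J_{S_\mu}(x)$ can be cancelled by subtracting an element of $J_{S_\gamma}(x+\nu)\subset J_{S_\mu}(x)$. By induction on $\mu$, each $J_{S_\mu}(x)$ lies in the right side of \eqref{generate}. Every element of $J(x)$ belongs to $J_{S_\mu}(x-\nu)$ for some $\mu$ and $\nu$, so \eqref{generate} follows.

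For $f\in K(\cN\cap\cN')$ and almost every $x$, the map $c\mapsto c(\widehat f)$ on $\cN'\cap\cC(x+\mathcal H)$ vanishes on the relations that also belong to $\cN$. It therefore defines a linear functional $f^x$ on $J(x)$. Given $f_0,\dots,f_{n_S}\in K(\cN\cap\cN')$, the subspace
$$\Big\{a\in\C^{n_S+1}:\ \sum_ia_if_i^x=0\text{ on }J_S(x)\Big\}$$
is nonzero, measurable in $x$, and depends only on $x+\Lambda'$. So it is almost everywhere constant. Choose $a\ne0$ in it. By \eqref{generate}, $\sum_ia_if_i^x$ vanishes on all of $J(x)$ for almost every $x$, and hence $\sum_ia_if_i\in X$. Thus $X$ has codimension at most $n_S$.
\end{proof}

We can now answer Baggett's problem for all expansive dilations.

\begin{theorem}\label{real}
If $A$ is a real expansive matrix and $\Psi$ is a Parseval multiwavelet with finitely many generators, then $\bigcap_{n\in\Z}V_n(\Psi)=\{0\}$.
\end{theorem}
\begin{proof}
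In the notation of Lemma \ref{structure}, put $K_t=K(\cN^1\cap\dots\cap\cN^t)$. Each $K_t$ is invariant under $D^{\pm\rho}$. We have $K_0=\{0\}$ and $\bigcap_nV_n(\Psi)\subset K_{s_0}$, so it suffices to prove that $K_t=K_{t-1}$ for $1\le t\le s_0$.

Let $\Lambda_*=\sum_s\Lambda_s$ and $\Delta=\sum_s\Delta_s$. By Lemma \ref{structure}(3), there is a positive multiple $\sigma$ of $\rho$ with $\Delta\subset B^{-\sigma}\Delta$, and $\Lambda_*$ is the increasing union of the groups $B^{-\sigma n}\Delta$.

Let $\cN'=\cN^1\cap\dots\cap\cN^{t-1}$. Let $X_n$ be the closed subspace of those $f\in K_t$ for which $\widehat f$ is annihilated by $\cN'\cap\cC(x+B^{-\sigma n}\Delta)$ for almost every $x$. The $X_n$ decrease, and $X_n=D^{-\sigma n}X_0$ by the invariance of $\cN'$. Since $\cN'$ splits over $\Lambda_*$, we have $\bigcap_nX_n=K_{t-1}$.

By Lemma \ref{codim}, applied with $\cN=\cN^t$, the space $X_0$ has finite codimension in $K_t$. Its subspace $X_1=D^{-\sigma}X_0$ has the same codimension, so $X_1=X_0$. Therefore $K_t\ominus X_0$ is a finite-dimensional space invariant under $D^\sigma$. But $D^\sigma$ has no eigenvectors, because $D^n\to0$ weakly. Hence $X_n=X_0=K_t$ for every $n$, and $K_{t-1}=K_t$.
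\end{proof}

The examples of \cite{BR05} show that tightness of the frame cannot be dropped from Theorem \ref{real}. We finish by showing that the other two hypotheses are needed as well.

\begin{example}
Let $A=2$ and $g(x)=e^{-x^2}$, and for $k\in\Z$ put
$$\widehat{\psi_k}(x)=\big(g(x/2)-g(x)\big)^{1/2}\chi_{[k,k+1)}(x).$$
Then $\sum_k\|\psi_k\|^2<\infty$. The frame operator of the functions at scale $j$ multiplies $\widehat f$ by $g(2^{-j-1}x)-g(2^{-j}x)$. These multipliers sum to $1$ over all $j$, and to $g>0$ over $j<0$. So this infinite family generates a Parseval frame whose space of negative dilates is all of $L^2(\R)$.
\end{example}

The last example modifies the orthonormal wavelets of van Velthoven and Voigtlaender \cite{VV}, which in turn use a construction of Bownik and Rzeszotnik. We replace their orthonormal basis of translates by a frame whose tails are all complete.

\begin{example}
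Let $b=3/2$ and $A=\operatorname{diag}(1/b,2)$, so that $|\det A|=4/3$. Partition the positive integers into infinite sets $I_{m,a}$, with $m\in\Z$ and $a\ge1$. For each of these, choose integers $t_n$ such that $\Z$ is the disjoint union of the classes $t_n+2^n\Z$, $n\in I_{m,a}$. To do so, enumerate $\Z$ and, for increasing $n$, let $t_n$ be the first integer not yet covered. For $n\in I_{m,a}$ put
$$\widehat{g_n}(\eta)=2^{-a/2}e^{2\pi it_n\eta}\chi_{[m,m+1)}(\eta).$$
The functions $g_n(\cdot+2^n\ell)$, with $n\ge1$ and $\ell\in\Z$, form a Parseval frame for $L^2(\R)$. They remain complete when finitely many $n$ are omitted, because for each $m$ some $I_{m,a}$ is left intact.

Let $E_s=\{\xi:\frac12b^{-s}\le|\xi|<\frac12b^{1-s}\}$ for $s\in\Z$, and let $\mathcal F$ be the Fourier transform in the first variable. Define $\psi\in L^2(\R^2)$ by
$$\mathcal F\psi(\xi,y)=\sum_{n\ge1}\chi_{E_n}(\xi)\,2^{n/2}g_n(2^ny).$$
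For $\xi\in E_s$ and $n=s-j\ge1$,
$$\mathcal F(D^jT_{(k,\ell)}\psi)(\xi,y)=b^{j/2}e^{2\pi ikb^j\xi}\;2^{s/2}g_n(2^sy+2^n\ell).$$
This function vanishes for $|\xi|\ge b^{-j}/2$, and the exponential factors form an orthonormal basis on the remaining interval. Hence
$$\sum_k|\langle f,D^jT_{(k,\ell)}\psi\rangle|^2=\sum_{s>j}\int_{E_s}\big|\langle\mathcal Ff(\xi,\cdot),\,2^{s/2}g_{s-j}(2^s\cdot+\,2^{s-j}\ell)\rangle\big|^2d\xi.$$
Summing over $j$ and $\ell$ shows that $\psi$ is a Parseval wavelet. If $f\perp V_0(\psi)$, then for almost every $\xi\in E_s$ the function $\mathcal Ff(\xi,2^{-s}\,\cdot)$ is orthogonal to all $g_n(\cdot+2^n\ell)$ with $n>\max(s,0)$, and so it vanishes. Thus $V_n(\psi)=L^2(\R^2)$ for every $n$, and expansiveness cannot be replaced by $|\det A|>1$.
\end{example}

\begin{thebibliography}{CCMW}

\bibitem[BCM]{BCM} L. W. Baggett, J. E. Courter and K. D. Merrill, \emph{The construction of wavelets from generalized conjugate mirror filters in $L^2(\R^n)$}, Appl. Comput. Harmon. Anal. \textbf{13} (2002), 201--223.

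\bibitem[BFMP]{BFMP} L. W. Baggett, V. Furst, K. D. Merrill and J. A. Packer, \emph{Generalized filters, the low-pass condition, and connections to multiresolution analyses}, J. Funct. Anal. \textbf{257} (2009), 2760--2779.

\bibitem[BJMP]{BJMP} L. W. Baggett, P. E. T. Jorgensen, K. D. Merrill and J. A. Packer, \emph{Construction of Parseval wavelets from redundant filter systems}, J. Math. Phys. \textbf{46} (2005), 083502.

\bibitem[BMM]{BMM} L. W. Baggett, H. A. Medina and K. D. Merrill, \emph{Generalized multi-resolution analyses and a construction procedure for all wavelet sets in $\R^n$}, J. Fourier Anal. Appl. \textbf{5} (1999), 563--573.

\bibitem[Bo00]{Bo00} M. Bownik, \emph{The structure of shift-invariant subspaces of $L^2(\R^n)$}, J. Funct. Anal. \textbf{177} (2000), 282--309.

\bibitem[Bo09]{Bo09} M. Bownik, \emph{Intersection of dilates of shift-invariant spaces}, Proc. Amer. Math. Soc. \textbf{137} (2009), 563--572.

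\bibitem[BR05]{BR05} M. Bownik and Z. Rzeszotnik, \emph{On the existence of multiresolution analysis for framelets}, Math. Ann. \textbf{332} (2005), 705--720.

\bibitem[BR09]{BR09} M. Bownik and Z. Rzeszotnik, \emph{Construction and reconstruction of tight framelets and wavelets via matrix mask functions}, J. Funct. Anal. \textbf{256} (2009), 1065--1105.

\bibitem[BR20]{BR20} M. Bownik and Z. Rzeszotnik, \emph{Open problems in wavelet theory}, in: Operator Theory, Operator Algebras and Their Interactions with Geometry and Topology, Birkh\"auser, 2020, 77--100.

\bibitem[BJ]{BJ} O. Bratteli and P. E. T. Jorgensen, \emph{Wavelets through a Looking Glass}, Birkh\"auser, 2002.

\bibitem[CCMW]{CCMW} C. K. Chui, W. Czaja, M. Maggioni and G. Weiss, \emph{Characterization of general tight wavelet frames with matrix dilations and tightness preserving oversampling}, J. Fourier Anal. Appl. \textbf{8} (2002), 173--200.

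\bibitem[Dai]{Dai} X. Dai, \emph{The answer to Baggett's problem is affirmative}, preprint, arXiv:2210.01030.

\bibitem[DHPS]{DHPS} D. E. Dutkay, D. Han, G. Picioroaga and Q. Sun, \emph{Orthonormal dilations of Parseval wavelets}, Math. Ann. \textbf{341} (2008), 483--515.

\bibitem[El]{El} G. Elek, \emph{On the analytic zero divisor conjecture of Linnell}, Bull. London Math. Soc. \textbf{35} (2003), 236--238.

\bibitem[EPSW]{EPSW} G. Everest, A. van der Poorten, I. Shparlinski and T. Ward, \emph{Recurrence Sequences}, Amer. Math. Soc., 2003.

\bibitem[Han]{Han} B. Han, \emph{Homogeneous wavelets and framelets with the refinable structure}, arXiv:1707.01453.

\bibitem[HLW]{HLW} E. Hern\'andez, D. Labate and G. Weiss, \emph{A unified characterization of reproducing systems generated by a finite family, II}, J. Geom. Anal. \textbf{12} (2002), 615--662.

\bibitem[L]{L} W. M. Lawton, \emph{Tight frames of compactly supported affine wavelets}, J. Math. Phys. \textbf{31} (1990), 1898--1901.

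\bibitem[PSWX]{PSWX} M. Paluszy\'nski, H. \v Siki\'c, G. Weiss and S. Xiao, \emph{Generalized low pass filters and MRA frame wavelets}, J. Geom. Anal. \textbf{11} (2001), 311--342.

\bibitem[RS97]{RS} A. Ron and Z. Shen, \emph{Affine systems in $L_2(\R^d)$: the analysis of the analysis operator}, J. Funct. Anal. \textbf{148} (1997), 408--447.

\bibitem[RS03]{RS03} A. Ron and Z. Shen, \emph{The wavelet dimension function is the trace function of a shift-invariant system}, Proc. Amer. Math. Soc. \textbf{131} (2003), 1385--1398.

\bibitem[Ta]{Ta} M. Takesaki, \emph{Theory of Operator Algebras I}, Springer, 1979.

\bibitem[VV]{VV} J. T. van Velthoven and F. Voigtlaender, \emph{Wavelet orthonormal bases for nonexpansive dilations}, preprint, arXiv:2609.08746.

\end{thebibliography}
\end{document}
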